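\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\def\step#1#2{\smallskip\emph{Step~#1}~[#2].}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\degree}{\mathrm{d}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Irrationality of symmetric products]{On the degree of irrationality of symmetric products of curves}
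\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g$ and let $C^{(k)}$ be its $k$-fold symmetric product, with $2\leq k\leq g-2$.
We prove that a generically finite dominant rational map from $C^{(k)}$ is either birational or of degree at least $(cg/k^7)^k$, where $c>0$ is an absolute constant.
Hence, for every fixed $k$, the degree of irrationality of $C^{(k)}$ has order exactly $g^k$.
The proof combines a specialization of $C$ with a product theorem on the powers of an auxiliary curve, which is obtained from Schiffer variations and a spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible complex projective variety of dimension $k$.
Its \emph{degree of irrationality} $\degree_r(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^k$; for a curve, this is the gonality.
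We study this number when $X=C^{(k)}$ is the $k$-fold symmetric product of a very general curve $C$ of genus $g$.

The problem goes back to Bastianelli, who proved that $\degree_r(C^{(2)})\geq g-1$ for $g\geq 4$ (see \cite[Theorem 1.3]{Ba}).
He also observed that a birational model of $C$ of degree $\delta$ in $\PP^k$ gives a map $C^{(k)}\dashrightarrow \PP^k$ of degree $\binom{\delta}{k}$, which sends $k$ points to the hyperplane they span.
The least such degree is $\delta_k=k+\lceil kg/(k+1)\rceil$.
His conjecture in \cite[Remark 6.7]{Ba} predicts in particular that $\degree_r(C^{(k)})$ has the same order of growth as $\binom{\delta_k}{k}$, namely $g^k$.

For arbitrary $k$, a theorem of Alzati and Pirola gives $\degree_r(C^{(k)})\geq k+1$ (cf. \cite[Proposition 6.1]{Ba}), and the work of Bastianelli and Picoco \cite{BP} on covering gonality gives bounds linear in $g$ for $k=3,4$.
More recently, Izadi, Martin and Zhang \cite{IMZ} computed $\degree_r(C^{(2)})$ for several classes of curves whose gonality is small compared with the genus, and Moretti and Rojas \cite{MR} proved that $\degree_r(C^{(g)})\leq 2^g$.
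We refer to \cite{CM} for a survey.

\smallskip
Our main result establishes the predicted order of growth for all $k$, and it makes no assumption on the target of the map.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property.
Let $C$ be a very general curve of genus $g$, let $2\leq k\leq g-2$, and let $F\colon C^{(k)}\dashrightarrow Y$ be a dominant rational map onto a variety of dimension $k$.
If $F$ is not birational, then
\[
\deg F\geq \left(\frac{c\,g}{k^7}\right)^{k}.
\]
\end{theorem}

Since $C^{(k)}$ is not rational and $\delta_k\leq g+k$, we obtain the following.

\begin{corollary}\label{cor}
For $C$ and $k$ as above,
\[
\left(\frac{c\,g}{k^7}\right)^{k}\leq \degree_r(C^{(k)})\leq\binom{g+k}{k}.
\]
In particular, for every fixed $k\geq 2$ the ratio $\degree_r(C^{(k)})/g^k$ lies between two positive constants.
Moreover, $\log \degree_r(C^{(k)})\sim k\log g$ whenever $g\to\infty$ and $k=g^{o(1)}$.
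\end{corollary}

We do not determine the leading constant.
Nor do we claim that the exponent $7$ is optimal: the upper bound leaves room for the exponent $1$, and Theorem \ref{main} is empty when $k^7\geq cg$.

\smallskip
As in \cite{LP,Ba}, the proof starts from the Cayley-Bacharach condition satisfied by a general fiber of $F$.
In the spirit of \cite{CS}, we first specialize $C$.
The special curve lies on the surface $A^{(2)}$, where $A$ is an auxiliary curve of genus about $\sqrt g/2$.
A fiber then lifts to a finite set $Z\subset A^{2k}$, which is invariant under a transitive group of permutations of the coordinates and is not separated by the bicanonical system.
By the Kawamata-Viehweg theorem, the Seshadri constant of the canonical class at $Z$ is therefore small.
This way of passing from separation of points to degrees of curves is used for complete intersections in \cite{Ch,CCZ}.

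The main task is to deduce that $Z$ is large.
We do so by a gap argument modelled on Faltings' product theorem \cite{Fa} and on \cite{EKL}.
Its new input is a lower bound for the degree of the normal bundle of a moving curve in a power of $A$ (Proposition \ref{normal}).
Schiffer variations of $A$ give many meromorphic sections of that bundle, and we compare their products with a bound on sections of vector bundles on $A$.
First order deformations and Clifford-type bounds are played against each other in a related way in \cite{LL}.
Our bound comes instead from the first eigenvalue of the Laplacian, and it is a variant of inequalities of Yang and Yau \cite{YY} and of Arezzo, Ghigi and Loi \cite{AGL}.

\smallskip
Section \ref{prelim} collects the preliminary material.
In Section \ref{secnormal} we estimate normal bundles of curves in powers of $A$, and in Section \ref{secbase} we apply these estimates to base loci.
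Theorem \ref{main} is proved in Section \ref{secirr}.

\begin{notation}
Varieties are irreducible and defined over $\CC$, and points are closed points.
A \emph{very general} point is one outside a countable union of proper closed subsets.
We write $\mu(\cE)$ for the slope of a vector bundle on a curve, $\mu_{\max}(\cE)$ for the largest slope of a subsheaf, and $p_g$ for the geometric genus.
\end{notation}

\section{Preliminaries}\label{prelim}

\subsection{Seshadri constants}\label{sesh}

Let $X$ be a smooth projective variety, $L$ an ample divisor and $Z\subset X$ a finite set. We put
\[
\epsilon(L;Z):=\inf_G\frac{L\cdot G}{\sum_{z\in Z}\mult_zG},
\]
where $G$ runs over the irreducible curves meeting $Z$.
If $\pi$ is the blow-up of $Z$ and $E$ is its exceptional divisor, then $\pi^*L-tE$ is ample for $0<t<\epsilon(L;Z)$.
The vanishing theorems of Serre and of Kawamata-Viehweg give two standard facts (cf. \cite[Section 5.1]{La}).
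\begin{itemize}
\item[(a)] If $0<t<\epsilon(L;Z)$ is rational, then $H^0(rL)\to H^0(rL\otimes\cO_X/\mathcal I_Z^{rt})$ is surjective for all large and divisible $r$.
\item[(b)] If $\epsilon(L;Z)>\dim X$, then $H^0(K_X+L)\to H^0((K_X+L)|_Z)$ is surjective.
\end{itemize}

\subsection{The auxiliary curve}\label{aux}

By \cite{Mi}, there is a constant $\lambda>0$ such that in every large genus there are closed hyperbolic surfaces whose first positive Laplace eigenvalue $\lambda_1$ exceeds $\lambda$.
Hence we may fix, once and for all, an integer $b\geq1$ such that in every genus $h\geq 3$ some hyperbolic surface has $\lambda_1>8/b$.
This condition is open in the classical topology of $\mathcal M_h$.
So for every $h\geq 3$ there is a smooth curve $A$ of genus $h$ such that
\begin{itemize}
\item[(A1)] the hyperbolic metric of $A$ has $\lambda_1>8/b$;
\item[(A2)] the point $[A]$ lies on no proper closed subset of $\mathcal M_h$ defined over $\QQ$.
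\end{itemize}
From now on $A$ denotes such a curve, and
\[
a:=2h-2=\deg K_A.
\]
We write $K$ for the canonical class of a power $A^l$, so that $K^l=l!\,a^l$, and we call \emph{coordinates} the projections $x_1,\dots,x_l\colon A^l\to A$.
Property (A1) is used only in the next lemma.

\begin{lemma}\label{sections}
If $\cE$ is a vector bundle on $A$ with $\mu_{\max}(\cE)\leq a/b$, then $h^0(\cE)\leq 2\,\mathrm{rk}\,\cE$.
\end{lemma}

\begin{proof}
By the Harder-Narasimhan and Jordan-H\"older filtrations, we may assume that $\cE$ is stable, of rank $\rho$ and slope $\mu\leq a/b$.
By the Narasimhan-Seshadri theorem it has a Hermite-Einstein metric.
In this proof integrals are averages with respect to the hyperbolic metric, whose area is $2\pi a$, and operators carry the Hilbert-Schmidt norm.
For a holomorphic section $s$, the Weitzenb\"ock formula gives $\int|\nabla s|^2=\frac{\mu}{a}\int|s|^2$.

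Let $s_1,\dots,s_n$ be an orthonormal basis of $H^0(\cE)$, let $\mathrm{ev}_p\colon H^0(\cE)\to\cE_p$ be the evaluation, and put $\Psi(p):=(\mathrm{ev}_p^*\mathrm{ev}_p)^{1/2}$.
Then $\int\Psi^2=\mathrm{Id}$.
The Araki-Yamagami inequality \cite{AY} states that $\|(S^*S)^{1/2}-(T^*T)^{1/2}\|\leq\sqrt2\,\|S-T\|$.
Identifying nearby fibers by parallel transport, we deduce that $\Psi$ is Lipschitz and that $\|d\Psi\|^2\leq 2\sum|\nabla s_i|^2$ almost everywhere.

Let $\Psi_0:=\int\Psi$.
Then $\mathrm{Id}-\Psi_0^2=\int(\Psi-\Psi_0)^2$ is positive semidefinite, and the Poincar\'e inequality gives
\[
n-\|\Psi_0\|^2=\int\|\Psi-\Psi_0\|^2\leq\frac{2\mu n}{a\lambda_1}\leq\frac n4 .
\]
Let $\Pi_p$ be the orthogonal projection onto $\ker\Psi(p)$, a subspace of codimension at most $\rho$.
Since $\Psi_0^2\leq\mathrm{Id}$, we have
\[
\|\Psi(p)-\Psi_0\|^2\geq\|\Psi_0\Pi_p\|^2\geq\|\Psi_0\|^2-\rho\geq \frac{3n}{4}-\rho .
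\]
Averaging over $p$, we get $n/4\geq 3n/4-\rho$.
\end{proof}

\subsection{Derivations}

We fix a countable algebraically closed field $\KK\subset\CC$ and a model of $A$ over $\KK$.

\begin{definition}
A point of $A^l$ is \emph{generic} if it lies on no proper closed subset defined over $\KK$.
A subvariety of $A^l$ is \emph{moving} if it contains a generic point.
\end{definition}

A very general point of a moving subvariety is generic, and forgetting some coordinates of a generic point gives a generic point.
Every $\theta\in\Der(\CC/\KK)$ acts through the coefficients on $\cO_{A^l}$ and on $H^0(A^l,rK)=H^0(A^l_\KK,rK)\otimes_\KK\CC$.
At a point $z$ we have $\theta(\mathfrak m_z^j)\subset\mathfrak m_z^{j-1}$ by the Leibniz rule.
The induced derivation of degree $-1$ of $\bigoplus\mathfrak m_z^j/\mathfrak m_z^{j+1}$ is $\CC$-linear, so it is the derivative along a tangent vector $\theta(z)$.

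\begin{lemma}\label{diff}
Let $\sigma\in H^0(A^l,rK)$.
\begin{itemize}
\item[$\mathrm{(i)}$] $\mult_z(\theta\sigma)\geq\mult_z\sigma-1$ for all $z\in A^l$ and $\theta\in\Der(\CC/\KK)$.
\item[$\mathrm{(ii)}$] If $z$ is generic, the vectors $\theta(z)$ span $T_zA^l$.
\item[$\mathrm{(iii)}$] Let $V$ be moving, and suppose that $\theta_1\cdots\theta_j\sigma$ vanishes on $V$ for all $0\leq j<s$ and all $\theta_i\in\Der(\CC/\KK)$. Then $\sigma$ has multiplicity at least $s$ along $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) was observed above.
Let $t_1,\dots,t_l$ be a transcendence basis of $\KK(A^l)$ over $\KK$.
At a generic point $z$ the functions $t_i-t_i(z)$ are local parameters, and $\theta$ sends them to $-\theta(t_i(z))$.
The numbers $t_i(z)$ are algebraically independent over $\KK$, so these values can be prescribed arbitrarily. This proves (ii).
Consequently, if $\sigma$ has multiplicity exactly $j$ at a generic point $z$, some $\theta_1\cdots\theta_j\sigma$ does not vanish at $z$. This gives (iii).
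\end{proof}

Property (A2) provides further derivations, which are the algebraic form of Schiffer variations.
We say that a derivation of a function field is \emph{regular} at a point if it preserves the local ring.

\begin{lemma}\label{schiffer}
Let $p\in A$ and let $t$ be a local parameter at $p$.
There is a derivation $\theta_p$ of $\CC(A)$ with $\theta_p(\CC)\subset\CC$, such that $\theta_p$ is regular on $A\setminus\{p\}$ and $\theta_p-t^{-1}\partial_t$ is regular at $p$.
\end{lemma}

\begin{proof}
By smoothness, a derivation of $\CC$ extends to regular derivations $\theta'$ on the affine curve $A\setminus\{p\}$ and $\theta''$ on a small affine neighbourhood of $p$.
The class of the \v Cech cocycle $\theta'-\theta''$ defines the Kodaira-Spencer map $\Der(\CC/\QQ)\to H^1(A,T_A)$.
By (A2), the curve $A$ is obtained from a versal family over a $\QQ$-variety $U$ through an embedding $\QQ(U)\subset\CC$.
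Every derivation $\QQ(U)\to\CC$ extends to $\CC$, so the Kodaira-Spencer map is surjective.
Choose a derivation whose class is that of the cocycle $t^{-1}\partial_t$.
After correcting $\theta'$ and $\theta''$ by regular vector fields we have $\theta'-\theta''=t^{-1}\partial_t$, and we take $\theta_p:=\theta'$.
\end{proof}

\subsection{Specialization}

The following is an analogue of the specialization of maps to ruled varieties used in \cite{CS}.

\begin{lemma}\label{special}
Suppose that for a very general curve $C$ of genus $g$ there is a dominant rational map of degree $d$ from $C^{(k)}$ to a smooth projective $k$-fold with $p_g=0$.
Then for every smooth curve $C_0$ with $2\leq g(C_0)\leq g$ there is a dominant rational map of degree at most $d$ from $C_0^{(k)}$ to a smooth projective $k$-fold $Y_0$ with $p_g(Y_0)=0$.
\end{lemma}

\begin{proof}
Attach elliptic tails to $C_0$ to get a stable curve of genus $g$.
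The given map spreads out over a variety dominating $\mathcal M_g$.
Choose a curve in $\overline{\mathcal M}_g$ which passes through the stable curve and meets an open set contained in the image of that variety.
After a finite base change we obtain:
\begin{itemize}
\item a smoothing $\mathcal C\to T$ of the stable curve over a smooth pointed curve $(T,0)$;
\item a projective morphism $f\colon\cY\to T$, with $\cY$ smooth, whose general fiber has $p_g=0$;
\item a dominant rational map $\mathcal X\dashrightarrow\cY$ of degree $d$ over $T$, where $\mathcal X$ is the relative $k$-fold symmetric product of the smooth locus of $\mathcal C\to T$.
\end{itemize}
The central fiber of the smooth variety $\mathcal X$ has a component birational to $C_0^{(k)}$.
Its valuation restricts to a divisorial valuation of $\CC(\cY)$, and the extension of residue fields has degree at most $d$.
After blowing up $\cY$, we may assume that the restricted valuation is centered at a smooth divisor $Y_0\subset f^{-1}(0)$.
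This gives a dominant map $C_0^{(k)}\dashrightarrow Y_0$ of degree at most $d$.

Adjunction gives an exact sequence $f_*\omega_\cY(Y_0)\to f_*\omega_{Y_0}\to R^1f_*\omega_\cY$.
The first sheaf is torsion-free of rank zero, hence it vanishes.
The last one is torsion-free by Koll\'ar's theorem \cite[Theorem 2.1]{Ko}.
Since the middle one is supported at $0$, we conclude that $p_g(Y_0)=0$.
\end{proof}

\section{Normal bundles of moving curves}\label{secnormal}

In this section and in the next one we fix an integer $m\geq 2$, we put
\[
M:=216\,b^2m^3,
\]
and we assume that $a\geq M$.

Let $G\subset A^l$ be an irreducible curve and let $x\colon\widetilde G\to A^l$ be its normalization.
We denote by $N_G$ the quotient of $x^*T_{A^l}$ by the saturation of $T_{\widetilde G}$.
It is a vector bundle of rank $l-1$ on $\widetilde G$, and we set $\nu(G):=\deg N_G$.
We first bound this number from below.

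\begin{proposition}\label{normal}
Let $2\leq l\leq m$ and let $G\subset A^l$ be a moving curve on which at least two coordinates are non-constant.
Let $e$ be the largest degree of a coordinate on $G$.
If $e<a^{2m}$, then
\[
\nu(G)>\frac{ae}{12\,bm}.
\]
\end{proposition}

\begin{proof}
We regard the coordinates as maps from $\widetilde G$, and we assume that $\deg x_1=e$.

\step{1}{Normal vector fields}
Let $\theta$ be a derivation of $\CC(A^l)$ which preserves $\CC$ and is regular at the general point of $G$.
The rule $f\mapsto(\theta f)|_G$, for $f$ in the ideal of $G$, defines a rational section $[\theta]$ of $N_G$.
This section is regular at $u\in\widetilde G$ whenever $\theta$ is regular at $x(u)$.
Indeed, extend $\theta|_\CC$ to a derivation $\theta'$ of $\cO_{\widetilde G,u}$.
Then $f\mapsto x^*(\theta f)-\theta'(x^*f)$ is a $\CC$-linear derivation, that is a germ of section of $x^*T_{A^l}$, and it maps to $[\theta]$.

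Since $x_1$ is not the only non-constant coordinate, the natural map $x_1^*T_A\to N_G$ is non-zero.
By Lemma \ref{diff}(ii) we can choose $\eta_1,\dots,\eta_{l-2}\in\Der(\CC/\KK)$ such that the map
\[
\omega\colon N_G\longrightarrow\det N_G,\qquad v\longmapsto v\wedge[\eta_1]\wedge\dots\wedge[\eta_{l-2}],
\]
is non-zero on the image of $x_1^*T_A$.

\step{2}{Sections with prescribed poles}
Let $p\in A$ be general, and let $D_p$ be the sum of the divisors $x_j^*p$ over the non-constant coordinates. Then $\deg D_p\leq me$.
The derivation $\theta_p$ of Lemma \ref{schiffer} acts on $\CC(A)\otimes_\CC\dots\otimes_\CC\CC(A)$ by the Leibniz rule, and hence on $\CC(A^l)$.
Near a point $z\in A^l$ it differs from a regular derivation by $\sum t_j^{-1}\partial_{t_j}$, where $t_j=t\circ x_j$ and the sum is over those $j$ with $x_j(z)=p$.
Therefore
\[
\sigma_p:=\omega([\theta_p])\in H^0\big(\widetilde G,(\det N_G)(D_p)\big).
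\]
Being moving, $G$ lies on no diagonal $\{x_1=x_j\}$.
As $p$ is general, at a point of $x_1^{-1}(p)$ no other coordinate takes the value $p$, and the map $x_1^*T_A\to\det N_G$ does not vanish.
Thus $\sigma_p$, seen as a rational section of $\det N_G$, has a pole at every point of $x_1^{-1}(p)$.

\step{3}{Products}
Put $n:=\lceil 2a^{1/3}\rceil\leq 3a^{1/3}$.
We construct line bundles $\cL_i$ on $\widetilde G$ and subspaces $S_i\subset H^0(\cL_i)$, starting from $\cL_0=\cO_{\widetilde G}$ and $S_0=\CC$.
Let $\cE_i\subset x_{1*}\cL_i$ be the subsheaf generated by $S_i$ and let $\rho_i$ be its rank.
Then $\rho_0=1$ and $\rho_i\leq e$.
Moreover, $\rho_i$ is the rank of the restriction of $S_i$ to a general fiber of $x_1$.

Given $\cL_i$ and $S_i$, choose a general set $P\subset A$ of $n$ points and put
\[
\cL_{i+1}:=\cL_i\otimes(\det N_G)\Big(\sum_{p\in P}D_p\Big),\qquad S_{i+1}:=\sum_{p\in P}\sigma_p\,S_i .
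\]
For distinct $p,p'\in P$, the divisor $D_{p'}$ is disjoint from $x_1^{-1}(p)$.
So in a relation $\sum\sigma_ps_p=0$ with $s_p\in S_i$, each $s_p$ must vanish on $x_1^{-1}(p)$. It follows that
\begin{equation}\label{growth}
\dim S_{i+1}\geq n\rho_i .
\end{equation}

\step{4}{Conclusion}
Suppose that $\nu(G)\leq ae/(12bm)$.
If $\cF\subset x_{1*}\cL_i$ is semistable, then $x_1^*\cF$ is semistable of slope $e\mu(\cF)$ and has a non-zero map to $\cL_i$.
Hence for $i\leq 6m$ we have
\[
\mu_{\max}(\cE_i)\leq\frac{\deg\cL_i}{e}\leq 6m\Big(\frac{a}{12bm}+mn\Big)\leq\frac{a}{2b}+18m^2a^{1/3}\leq\frac ab ,
\]
because $a\geq M$ implies $a^{2/3}\geq 36bm^2$.
Lemma \ref{sections} now gives $\dim S_i\leq 2\rho_i$ for $i\leq 6m$.
Together with (\ref{growth}), this yields $e\geq\rho_{6m}\geq(n/2)^{6m}\geq a^{2m}$, against the assumption.
\end{proof}

The bound from above is in terms of a Seshadri constant.

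\begin{lemma}\label{upper}
Let $l\geq2$ and $W:=A^{l-1}$.
Let $G\subset A\times W$ be an irreducible curve dominating the first factor, and let $Z\subset W$ be its fiber over a point $p\in A$ above which $G$ is smooth and \'etale over $A$. Then
\[
\epsilon(K_W;Z)\,\nu(G)\leq l\,(K_W\cdot G).
\]
\end{lemma}

\begin{proof}
Put $w:=l-1$.
Fix a rational number $0<t<\epsilon(K_W;Z)$, let $r$ be large and divisible, and put $s:=rt$.
The direct image on $A$ of the pullback of $\cO_W(rK_W)$ is the trivial bundle $\cF_0:=H^0(W,rK_W)\otimes\cO_A$.
Let $\cF_j\subset\cF_0$ be the subsheaf of sections having multiplicity at least $j$ along $G$.

The $j$-jet of a local section of $\cF_j$ is a section of $x^*(\Sym^j\Omega_{A^l}\otimes\cO(rK_W))$.
It lies in the subbundle
\[
\mathcal V_j:=\Sym^jN_G^\vee\otimes x^*\cO(rK_W)
\]
at the general point, and hence everywhere.
Thus we have inclusions $\cF_j/\cF_{j+1}\subset x_{1*}\mathcal V_j$.

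Near $p$, the subscheme defined by $\mathcal I_G^s$ is finite and flat over $A$, and its fiber is defined by $\mathcal I_Z^s$.
By \ref{sesh}(a), the rank of $\cF_0/\cF_s$ is the length of this fiber, which equals $\sum_{j<s}\mathrm{rk}\,x_{1*}\mathcal V_j$.
So for $j<s$ the inclusions above are between sheaves of the same rank.
Now $\cF_0/\cF_s$ is globally generated, and $\deg x_{1*}\mathcal V_j\leq\deg\mathcal V_j$ by Riemann-Roch and Hurwitz. Therefore
\begin{align*}
0\leq\deg(\cF_0/\cF_s)&\leq\sum_{j<s}\binom{j+w-1}{w-1}\Big(r\,(K_W\cdot G)-\frac{j\,\nu(G)}{w}\Big)\\
&=\binom{s+w-1}{w}\Big(r\,(K_W\cdot G)-\frac{(s-1)\,\nu(G)}{w+1}\Big).
\end{align*}
We conclude by letting $r\to\infty$ and then $t\to\epsilon(K_W;Z)$.
\end{proof}

\section{Base loci on powers of the auxiliary curve}\label{secbase}

Comparing the two estimates, we obtain a form of product theorem.

\begin{proposition}\label{product}
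Let $l\leq m$ and $r\geq1$, and let $R\subset H^0(A^l,rK)$ be a non-zero subspace.
Let $V$ be a moving irreducible component of the base locus of $R$, along which every section in $R$ has multiplicity at least $rM$.
Then some coordinate is constant on $V$.
\end{proposition}

\begin{proof}
Suppose that no coordinate is constant, so that $1\leq\dim V\leq l-1$.

\step{1}{Reduction to a curve}
Choose a minimal set $J$ of indices whose coordinates are algebraically dependent on $V$.
It has at least two elements, say $i$ and $j$.
Extend $J\setminus\{j\}$ to a set $J'$ of $\dim V$ indices whose coordinates are independent on $V$.
Then $x_i$ is not algebraic over the coordinates in $J'\setminus\{i\}$.
Neither is $x_j$, because $x_i$ is algebraic over the coordinates in $J\setminus\{i\}$.

Take a very general point $z\in V$ and fix the coordinates in $J'\setminus\{i\}$ at their values at $z$.
This defines a slice of $A^l$ which is again a power of $A$, and $K$ restricts to its canonical class.
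The intersection of $V$ with the slice has a one-dimensional component $G$ through $z$.
The curve $G$ is moving in the slice, and $x_i$, $x_j$ are non-constant on it.
As $z$ lies on no other component of the base locus, $G$ is a component of the base locus of the restricted system.

We replace $A^l$ by the slice and $R$ by its restriction.
Every section in $R$ still has multiplicity at least $rM$ along $G$.

\step{2}{The degree of $G$}
We construct effective cycles $\Gamma_0=A^l,\Gamma_1,\dots,\Gamma_{l-1}$, with $\Gamma_n$ of codimension $n$, all of whose components contain $G$.
For $n\leq l-2$ no component of $\Gamma_n$ lies in the base locus.
We intersect $\Gamma_n$ with the divisor of a general section in $R$, and we discard the components not containing $G$; the result is $\Gamma_{n+1}$.
By induction and \cite[Corollary 12.4]{Fu}, we have $\mult_G\Gamma_n\geq(rM)^n$ and $K^{l-n}\cdot\Gamma_n\leq r^nK^l$.
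For $n=l-1$ this gives $K\cdot G\leq K^l=l!\,a^l$.
Hence the largest degree $e$ of a coordinate on $G$ satisfies $e\leq l!\,a^{l-1}<a^{2m}$.

\step{3}{Conclusion}
Write $A^l=A\times W$, where $G$ dominates the first factor, and let $Z\subset W$ be the fiber of $G$ over a general point $p$.
The points of $Z$ are isolated base points of the restriction of $R$ to $\{p\}\times W$.
So, for every irreducible curve $G'\subset W$ meeting $Z$, some restricted section does not vanish on $G'$.
That section has multiplicity at least $rM$ at each point of $Z$, whence $K_W\cdot G'\geq M\sum_{z\in Z}\mult_zG'$.
Thus $\epsilon(K_W;Z)\geq M$.
By Proposition \ref{normal} and Lemma \ref{upper},
\[
M\,\frac{ae}{12\,bm}< l\,(K_W\cdot G)\leq m^2ae .
\]
This means that $M<12bm^3$, which contradicts the definition of $M$.
\end{proof}

We can now show that a moving curve with small Seshadri quotient passes through many points.

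\begin{theorem}\label{many}
Let $Z\subset A^m$ be a finite set and let $G\subset A^m$ be a moving curve such that
\begin{equation}\label{exceptional}
K\cdot G<M\sum_{z\in Z}\mult_zG .
\end{equation}
If exactly $l$ coordinates are non-constant on $G$, then
\[
\#(Z\cap G)\geq\Big(\frac{a}{3M}\Big)^{l}.
\]
\end{theorem}

\begin{proof}
We replace $Z$ by $Z\cap G$ and we forget the constant coordinates.
So $G$ is a moving curve in $A^l$ with no constant coordinate, and (\ref{exceptional}) still holds.

Suppose that $\#Z<(a/3M)^l$.
Since $l!\geq(l/3)^l$, we have $(lM)^l\,\#Z<K^l$.
For $1\leq i\leq l$, let $R_i\subset H^0(A^l,rK)$ be the space of sections with multiplicity at least $irM$ at every point of $Z$.
Counting conditions, we see that $R_l\neq0$ for $r$ large.
By (\ref{exceptional}), every section in $R_1$ vanishes on $G$.
Hence we can choose a chain
\[
G\subset V_1\subset\dots\subset V_l\subsetneq A^l,
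\]
where $V_i$ is an irreducible component of the base locus of $R_i$.

For $l=1$ this is already absurd.
Otherwise, the dimensions of the $V_i$ lie between $1$ and $l-1$, so $V_i=V_{i+1}=:V$ for some $i$.
As $V$ contains $G$, it is moving and has no constant coordinate.
Let $\sigma\in R_{i+1}$.
By Lemma \ref{diff}(i), all the sections $\theta_1\cdots\theta_j\sigma$ with $j<rM$ belong to $R_i$, and so they vanish on $V$.
By Lemma \ref{diff}(iii), $\sigma$ has multiplicity at least $rM$ along $V$.
This contradicts Proposition \ref{product} applied to $R_{i+1}$.
\end{proof}

\section{Degree of irrationality}\label{secirr}

\subsection*{Proof of Theorem \ref{main}}
Let $F\colon C^{(k)}\dashrightarrow Y$ have degree $d\geq2$. We may assume that $Y$ is smooth and projective.
Put $m:=2k$, so that $M=1728\,b^2k^3$. We shall prove that
\begin{equation}\label{goal}
d\geq\Big(\frac{g}{72\,kM^2}\Big)^{k},
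\end{equation}
which is the assertion with $c^{-1}=72\cdot1728^2\,b^4$.
There is nothing to prove unless $g>72kM^2$.
Let $a$ be the largest even integer with $a^2<g$.
Then $a\geq\sqrt g/2\geq M$, and we fix a curve $A$ of genus $h=a/2+1$ as in \ref{aux}.

\step{1}{$p_g(Y)=0$}
Let $\widetilde F\colon X\to Y$ be a resolution of $F$.
By \cite{Ma}, $H^{k,0}(X)=\bigwedge^kH^{1,0}(C)$.
The Hodge group of a very general curve is the full symplectic group, so the primitive part of $\bigwedge^kH^1(C,\QQ)$ is an irreducible Hodge structure.
Its image in $H^k(X,\QQ)$ contains $H^{k,0}(X)$.
Intersecting this image with $\widetilde F^*H^k(Y,\QQ)$, we see that $\widetilde F^*H^{k,0}(Y)$ is either zero or the whole of $H^{k,0}(X)$.

In the second case the canonical map of $C^{(k)}$ factors through $F$.
That map sends $k$ points to their span in the canonical space $\PP^{g-1}$ (cf. \cite[Section 2.3]{Ba}).
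Since $k\leq g-2$, it is birational onto its image by the general position theorem, and we would have $d=1$.
Therefore $p_g(Y)=0$.

\step{2}{The special curve}
The symmetric tensors $S:=\Sym^2H^0(A,K_A)\subset H^0(A^2,K)$ form a base-point-free system.
Let $q\in S$ lie on no proper closed subset defined over $\KK$, and let $B\subset A^2$ be its divisor.
Then $B$ is a smooth connected curve with $K_B=2K|_B$, so $2g(B)-2=4a^2$.

The involution exchanging the factors acts on $B$, and its fixed points are the points of $B$ on the diagonal. There are at most $2a$ of them.
By the Hurwitz formula, the quotient $C_0$ satisfies $2\leq g(C_0)\leq a^2+1\leq g$.
Lemma \ref{special} now provides a dominant rational map
\[
\Phi\colon B^k\longrightarrow C_0^{(k)}\dashrightarrow Y_0,\qquad p_g(Y_0)=0,\qquad \deg\Phi\leq 2^kk!\,d .
\]

We claim that $B^k\subset A^{m}$ is moving.
Let $U\subset(A^2)^k$ be the open set of $k$-tuples imposing independent conditions on $S$.
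The only sections in $S$ vanishing on $B$ are the multiples of $q$, and $\dim S>k$. Hence $B^k$ meets $U$.
The incidence variety $\Sigma\subset U\times S$ is a vector bundle over $U$.
So it is irreducible, it is defined over $\KK$, and it has dimension $k+\dim S$.
Its fiber over $q$ is the $k$-dimensional set $B^k\cap U$.
By the choice of $q$, a proper closed subset of $\Sigma$ defined over $\KK$ meets this fiber in dimension less than $k$.
Thus $B^k$ lies in no proper closed subset of $A^m$ defined over $\KK$, and the claim follows because $\KK$ is countable.

\step{3}{The Cayley-Bacharach condition}
Let $Z\subset A^m$ be the fiber of $\Phi$ over a very general point of $Y_0$.
It consists of $\deg\Phi$ points, which are all generic by the claim, and $\Phi$ is \'etale at each of them.
The trace under $\Phi$ of a holomorphic $k$-form on $B^k$ is a holomorphic form on $Y_0$, so it is zero.
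Hence a section of $K_{B^k}$ cannot vanish at all the points of $Z$ but one (cf. \cite[Proposition 4.2]{Ba}).

Since $K_{B^k}=2K|_{B^k}$, the map $H^0(A^m,2K)\to H^0(2K|_Z)$ is not surjective.
By \ref{sesh}(b) we have $\epsilon(K;Z)\leq m<M$.
So there is an irreducible curve $G\subset A^m$ satisfying (\ref{exceptional}), and $G$ is moving because it meets $Z$.

Let $I\subset\{1,\dots,m\}$ index the coordinates which are non-constant on $G$, let $l:=\#I\geq1$, and let $I^c$ be the complement of $I$.
By Theorem \ref{many}, one fiber of the projection $Z\to A^{I^c}$ has at least $(a/3M)^l$ points.

\step{4}{Monodromy and symmetry}
Since $B^k$ is irreducible and $Z$ is a general fiber, all the non-empty fibers of $Z\to A^{I^c}$ have the same cardinality $\beta$.
Indeed, $\beta$ is the degree of the map $B^k\dashrightarrow Y_0\times A^{I^c}$ onto its image.
Thus $\beta\geq(a/3M)^l$.
Moreover, $Z$ is invariant under the group $(\mathbb Z/2)^k\rtimes S_k$, which permutes the $m$ coordinates transitively.

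We conclude with a standard entropy inequality (cf. \cite{MT}), whose proof we include.
Let $\xi=(\xi_1,\dots,\xi_m)$ be a uniformly distributed point of $Z$ and let $H_j:=H(\xi_j\mid\xi_1,\dots,\xi_{j-1})$ denote the conditional entropies.
Then $\sum_jH_j=\log\#Z$.
For every set $J$ in the orbit of $I$ we have
\[
\log\beta=H(\xi_J\mid\xi_{J^c})\leq\sum_{j\in J}H_j ,
\]
by the chain rule and because conditioning does not increase entropy.
By transitivity, each index belongs to a fraction $l/m$ of these sets.
Averaging over $J$, we get $\log\beta\leq\frac lm\log\#Z$. Therefore
\[
2^kk!\,d\geq\#Z\geq\beta^{m/l}\geq\Big(\frac{a}{3M}\Big)^{2k}.
\]
Since $2^kk!\leq(2k)^k$ and $a^2\geq g/4$, inequality (\ref{goal}) follows. \qed

\begin{thebibliography}{AGL}

\bibitem[AY]{AY} H. Araki and S. Yamagami, \emph{An inequality for Hilbert-Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

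\bibitem[AGL]{AGL} C. Arezzo, A. Ghigi and A. Loi, \emph{Stable bundles and the first eigenvalue of the Laplacian}, J. Geom. Anal. \textbf{17} (2007), 375--386.

\bibitem[Ba]{Ba} F. Bastianelli, \emph{On symmetric products of curves}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2493--2519; arXiv:1001.5006.

\bibitem[BP]{BP} F. Bastianelli and N. Picoco, \emph{Covering gonality of symmetric products of curves and Cayley-Bacharach condition on Grassmannians}, arXiv:2208.00990.

\bibitem[Ch]{Ch} N. Chen, \emph{Multiplicative bounds for measures of irrationality on complete intersections}, arXiv:2111.05549.

\bibitem[CCZ]{CCZ} N. Chen, B. Church and J. Zhao, \emph{Curves on complete intersections and measures of irrationality}, preprint (2024).

\bibitem[CM]{CM} N. Chen and O. Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem[CS]{CS} N. Chen and D. Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma \textbf{8} (2020), e24.

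\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[Fa]{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[IMZ]{IMZ} E. Izadi, O. Martin and J. Zhang, \emph{On some birational invariants of symmetric squares of curves}, arXiv:2612.00298.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[LL]{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. \textbf{37} (2024), 683--729.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

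\bibitem[LP]{LP} A. F. Lopez and G. P. Pirola, \emph{On the curves through a general point of a smooth surface in $\PP^3$}, Math. Z. \textbf{219} (1995), 93--106.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology \textbf{1} (1962), 319--343.

\bibitem[MT]{MT} M. Madiman and P. Tetali, \emph{Information inequalities for joint distributions, with interpretations and applications}, IEEE Trans. Inform. Theory \textbf{56} (2010), 2699--2713.

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013), 267--300.

\bibitem[MR]{MR} F. Moretti and A. Rojas, \emph{Picard bundles and the degree of irrationality of Jacobians and Pryms}, arXiv:2605.18469.

\bibitem[YY]{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{7} (1980), 55--63.

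\end{thebibliography}

\end{document}
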